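# Universality of Period Doubling in the Area-Preserving Hénon Family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the period doubling cascade of the area-preserving Hénon family is infinite and universal. The family crosses transversally the stable manifold of a hyperbolic fixed point of renormalization, and its bifurcation parameters converge geometrically, at a rate common to all nearby analytic families. The proof uses neither a computer nor reversibility. It follows that universal cascades occur in every generic analytic unfolding of a conservative homoclinic tangency, and densely in the standard family at large parameters. A comparison with published computer-assisted bounds identifies our fixed point with the Eckmann–Koch–Wittwer fixed point.

## 1. Introduction

Around 1980 it was found numerically that area-preserving maps have their own version of Feigenbaum–Coullet–Tresser universality [BCGG, Bo, CEK, DP]. The basic example is the Hénon family
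$$H_a(x,y)=(1-ax^2-y,\;x).$$
Its elliptic fixed point doubles at $a_1=3$, and the resulting orbit of period two doubles at $a_2=4$. The experiments suggest that this goes on forever, and that
$$\lim_{n\to\infty}\frac{a_n-a_{n-1}}{a_{n+1}-a_n}=8.72\ldots\tag{1.1}$$

Collet, Eckmann and Koch [CEK] proposed an explanation by renormalization. Eckmann, Koch and Wittwer [EKW1, EKW2] then proved, with a computer, that the doubling operator on reversible maps has a hyperbolic fixed point. The dynamics of this map and its neighbours has since been studied in detail. Gaidashev and Johnson found horseshoes and heteroclinic tangles [GJ1] and invariant Cantor sets with zero Lyapunov exponents [GJ2]. Gaidashev, Johnson and Martens proved that these Cantor sets are rigid [GJM], using the spectral bounds of [GJ3].

Three basic questions have, as far as we know, remained open.

- The existing theory is local: the ball in [EKW2] has radius $6\cdot10^{-7}$. It does not show that the Hénon family belongs to the universality class, and so does not prove (1.1).
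- It assumes reversibility, which a typical area-preserving map does not have.
- No proof without a computer is known, even for the existence of the fixed point. Gaidashev and Koch [GK] outlined a programme for one, and [G] reduces the computer assistance in part of the argument.

This paper settles all three. We exhibit an explicit box of generating functions, a disc times an infinite-dimensional ball, which renormalization maps across itself. The box is large enough to contain the first renormalization of the Hénon family. Since the box is complex, the Schwarz lemma gives hyperbolicity and transversality, and the derivative of the operator never has to be estimated. This device comes from the crossed mappings of Hubbard and Oberste-Vorth [HO] and the theorem of Earle and Hamilton [EH].

The proximity of the fixed point to a Hénon-like map is well known [McK, GK]. What makes the estimates close by hand is a more specific fact. The correction to the Hénon generating function depends almost entirely on $x+y$, whereas renormalization only samples points where $x+y$ is small. Our domain and norm are adapted to this.

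Sections 2 and 3 define the operator and the box, and Section 4 states the results. Sections 5 and 6 contain all the estimates for the box. Section 7 proves hyperbolicity and Section 8 constructs the cascade. Section 9 treats the Hénon family and homoclinic tangencies. Section 10, the only one that uses a computer-assisted result, identifies the fixed point.

## 2. Renormalization for area-preserving twist maps

Subscripts on generating functions denote partial derivatives. A function $S(x,y)$ with $S_{12}\neq0$ generates the area-preserving map $(x,-S_1)\mapsto(y,S_2)$, which is reversible if $S$ is symmetric. We do not assume symmetry. Orbits correspond to sequences in which every three consecutive terms $x,z,y$ satisfy
$$E(x,z,y):=S_2(x,z)+S_1(z,y)=0 .$$

Write $\sigma=x+y$. We say that $S$ is in *normal form*, and write $S=(t,h)$, if
$$S=-\frac{t\sigma}2+\frac{\sigma^2}2+\frac{x^3+y^3}6+h,\qquad h=\frac{\alpha\sigma^3}{6}+\frac{\beta\,xy(x-y)}2+O(4).$$
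For $h=0$ the orbit equation is $x+y+2z+z^2=t$. The substitution $x\mapsto(1+x)/a$ turns its solutions into the orbits of $H_a$, with $a=t+3$. We put $S^H_a=(a-3,0)$.

Let $z(x,y)$ solve $E(x,z,y)=0$. The second iterate is generated by
$$\bar S(x,y)=S(x,z)+S(z,y).$$
Set
$$b_1=S_{12}(x,z),\quad b_2=S_{12}(z,y),\quad D=\partial_zE,\quad u=\frac{b_1}D,\quad v=\frac{b_2}D,\quad \varepsilon=u-v .$$
Then $z_x=-u$ and $z_y=-v$.

To bring $\bar S$ to normal form, choose $p$ with $\bar S_{11}+\bar S_{22}=2\bar S_{12}$ at $(p,p)$. With $\zeta=z(p,p)$, this reads
$$S_{11}(p,\zeta)+S_{22}(\zeta,p)=(b_1-b_2)^2/D. \tag{2.1}$$
At $(p,p)$ define
$$b=\bar S_{12}=-\frac{b_1b_2}{D},\qquad N=\frac{\bar S_{111}+\bar S_{222}-\bar S_{112}-\bar S_{122}}2,\qquad \lambda=\frac bN,\qquad \mu=\lambda b .$$

**Definition 2.1.** The renormalization of $S$ is
$$\mathcal RS(x,y)=\frac1{\lambda\mu}\bar S(p+\lambda x,\,p+\lambda y)+P(y)-P(x)+\text{const},$$
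where the polynomial $P$, of degree at most three, and the constant are chosen so that $\mathcal RS=(\tilde t,\tilde h)$ is in normal form. The branches of $z$ and $p$ are fixed in Lemma 5.1.

The new coefficients are
$$\mu\tilde t=-E(\zeta,p,\zeta),\qquad 2N\tilde\alpha=\bar S_{112}+\bar S_{122},\qquad 2N\tilde\beta=\bar S_{112}-\bar S_{122}.\tag{2.2}$$
The fourth derivatives of $\mathcal RS$ are those of $\bar S$ multiplied by $\lambda/N$.

The map generated by $\mathcal RS$ is conjugate to the second iterate of the map generated by $S$. An orbit $(X_k)$ of $\mathcal RS$ lifts to the orbit $x_{2k}=p+\lambda X_k$, $x_{2k+1}=z(x_{2k},x_{2k+2})$ of $S$. For symmetric $S$ we have $P=0$, and $\mathcal R$ is the operator of [EKW2] with a different affine normalization.

## 3. Some notation and definitions

We write $\langle c;r\rangle$ for the closed complex disc with centre $c$ and radius $r$. Products of discs with nonzero real centres are enclosed by the rule
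$$\Big|\prod z_j-\prod c_j\Big|\le\prod(|c_j|+r_j)-\prod|c_j|,$$
and quotients likewise, with $|c_j|-r_j$ in the denominator. All bounds are rounded outwards.

Our functions are holomorphic on the convex domain
$$\Omega=\{(x,y)\in\mathbb C^2:\ |x|<1.42,\ |y|<1.42,\ |x+y|<0.55\}.$$
We describe their fourth derivatives by
$$A=S_{1122},\quad B_1=S_{1112}-A,\quad B_2=S_{1222}-A,\quad C_1=S_{1111}-A,\quad C_2=S_{2222}-A.$$
The functions $h$ for which
$$\|h\|=\max\Big\{\frac{|\alpha|}{0.01},\ \frac{|\beta|}{0.003},\ \frac{\sup_\Omega|A|}{0.008},\ \frac{\sup_\Omega|B_i|}{0.003},\ \frac{\sup_\Omega|C_i|}{0.011}\Big\}$$
is finite form a complex Banach space. Let $\mathcal B(r)$ be the open ball of radius $r$ about $-0.028\,\sigma^3/6$, and let $\mathcal B=\mathcal B(1)$. On $\mathcal B$ we have
$$|\alpha+0.028|<0.01,\quad|\beta|<0.003,\quad|A|<0.008,\quad|B_i|<0.003,\quad|C_i|<0.011.\tag{3.1}$$

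Finally, set
$$\Delta=\langle1.08;0.18\rangle,\qquad \Delta'=\{|s-0.64|<0.65\}.$$
Note that $\Delta\cup\{0\}\subset\Delta'$. We call $\Delta\times\mathcal B$ *the box*. A *horizontal disc* is the graph of a holomorphic map $\gamma:\Delta'\to\mathcal B$.

## 4. Statement of the main results

**Main Theorem 1.** *The operator $\mathcal R$ is defined and holomorphic on the box, and has the following properties.*

1. *It has exactly one fixed point $S_*$ in the box. This point is real and symmetric, and its scalings satisfy $-0.272\le\lambda_*\le-0.23$ and $0.053\le\mu_*\le0.071$.*
2. *$D\mathcal R(S_*)$ has a simple real eigenvalue $\delta>1$, and the rest of its spectrum lies in a disc of radius less than one.*
3. *The points whose orbits never leave the box form the graph $W^s$ of a holomorphic function $\mathcal B\to\Delta$. Their orbits converge to $S_*$ exponentially. Every horizontal disc meets $W^s$ exactly once, and transversally.*

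**Definition 4.1.** A real family $F_a$ has a *universal cascade* if there is a strictly monotone sequence $a_n\to a_\infty$, $n\ge2$, such that:

1. for $a$ between $a_n$ and $a_{n+1}$, the map $F_a$ has an elliptic orbit $O_n(a)$ of minimal period $2^n$, depending continuously on $a$;
2. at $a_{n+1}$ the trace of $O_n$ crosses $-2$ transversally, and $O_{n+1}$ branches off from $O_n$;
3. $a_\infty-a_n=(C+o(1))\,\delta^{-n}$ for some $C\ne0$;
4. the renormalizations of $F_{a_\infty}$ converge exponentially to $S_*$, and their scalings to $\lambda_*$ and $\mu_*$.

**Main Theorem 2.** *The cascade of the Hénon family that begins with $a_1=3$, $a_2=4$ is infinite and universal. In particular, the limit (1.1) exists and equals $\delta$.*

*Moreover, there is $\eta>0$ with the following property. Every real-symmetric family $S_a$, holomorphic in $(a,x,y)$ and satisfying $|S_a-S^H_a|<\eta$ on $\langle4.08;0.2\rangle\times\Omega$, has a universal cascade, whether or not it is reversible.*

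Here "real-symmetric" means real for real arguments.

**Main Theorem 3.** *Let $f_\nu$ be a real-analytic family of symplectic surface diffeomorphisms which generically unfolds a quadratic homoclinic tangency at $\nu=0$. Then every neighbourhood of $0$ contains an interval on which some iterate of $f_\nu$, in suitable local coordinates, has a universal cascade.*

*In particular, for the standard family the accumulation points of universal cascades are dense in a half-line $[k_0,\infty)$.*

These three theorems use no computer. Section 10 shows that the computer-assisted bounds in [G] give $8.7202\le\delta\le8.7222$ and $\lambda_*=-0.2488\ldots$

## 5. Domain of analyticity of the renormalization

Let $S=(t,h)$ with $h\in\mathcal B$. Taylor's formula with integral remainder gives
$$\begin{aligned}
S_1&=-\tfrac t2+\sigma+\tfrac{x^2}2+\tfrac{\alpha\sigma^2}2+\beta\big(xy-\tfrac{y^2}2\big)+\tfrac16(\sigma^3A+x^3C_1+3x^2yB_1+y^3B_2),\\
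S_{11}&=1+x+\alpha\sigma+\beta y+\tfrac12(\sigma^2A+x^2C_1+2xyB_1),\\
S_{12}&=1+\alpha\sigma+\beta(x-y)+\tfrac12(\sigma^2A+x^2B_1+y^2B_2),\\
S_{111}&=1+w+xC_1+yB_1,\qquad S_{112}=w+\beta+xB_1,\qquad w=\alpha+\sigma A .
\end{aligned}$$
Here $A,B_i,C_i$ stand for weighted averages over the segment from $0$ to $(x,y)$, so they obey (3.1). The same $w$ occurs in all third derivatives. The remaining derivatives are obtained by exchanging $x\leftrightarrow y$, $1\leftrightarrow2$ and $\beta\leftrightarrow-\beta$.

Now let $(x,z),(z,y)\in\Omega$, with
$$|x|,|y|\le\hat x,\qquad |z|\le\hat z,\qquad |x+z|,|z+y|\le\hat\sigma .$$
Then $E=(1+z)^2-1-t+x+y+e$, where $e$ does not depend on $t$, and
$$|e|\le0.038\hat\sigma^2+0.0015\,|x-y|\,|x+y-2z|+\tfrac13\big[0.008\hat\sigma^3+0.011\hat z^3+0.003(3\hat z^2\hat x+\hat x^3)\big].\tag{5.1}$$
Similarly,
$$|D-2-2z|\le0.038|x+y+2z|+0.003|x-y|+0.008\hat\sigma^2+0.011\hat z^2+0.006\hat x\hat z,\tag{5.2}$$
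$$\begin{gathered}b_1=1+\alpha(x+z)+\beta(x-z)+r_1,\qquad b_2=1+\alpha(z+y)+\beta(z-y)+r_2,\\ |r_i|\le0.004\hat\sigma^2+0.0015(\hat x^2+\hat z^2).\end{gathered}\tag{5.3}$$

The third differential of $\Phi(x,z,y)=S(x,z)+S(z,y)$ is the cubic form
$$\begin{aligned}d^3\Phi={}&(1+f_1)dx^3+(1+f_2)dy^3+K\,dz^3+w_1(dx+dz)^3+w_2(dz+dy)^3\\&+3g_1\,dx^2dz+3k_1\,dx\,dz^2+3k_2\,dz^2dy+3g_2\,dz\,dy^2 ,\end{aligned}\tag{5.4}$$
with
$$|w_i-\alpha|\le0.008\hat\sigma,\qquad|f_i|\le0.011\hat x+0.003\hat z,\qquad|K-2|\le0.022\hat z+0.006\hat x,$$
$$|g_1-\beta|,\ |g_2+\beta|\le0.003\hat x,\qquad |k_1+\beta|,\ |k_2-\beta|\le0.003\hat z .$$

Put
$$U=\{(x,y):\ |x+1|\le0.4,\ |y+1|\le0.4,\ |x+y+2|\le0.18\}.$$

**Lemma 5.1.** *Let $S$ be in the box. For $(x,y)\in U$ the equation $E=0$ has a unique solution $z\in\langle1.02;0.1\rangle$. Equation (2.1) has a unique solution $p\in\langle-1;0.013\rangle$. Both depend holomorphically on the data, and the bounds of Table 1 hold.*

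| Quantity | On $U$ | At $(p,p)$ |
|---|---|---|
| $\hat x,\ \hat z,\ \hat\sigma$ | $1.4,\ 1.12,\ 0.52$ | $1.013,\ 1.076,\ 0.089$ |
| $z$ | $\langle1.02;0.1\rangle$ | $\langle1.02;0.056\rangle$ |
| $\lvert e\rvert$ | $0.03$ | $0.0095$ |
| $\lvert D-2-2z\rvert$ | $0.044$ | $0.027$ |
| $D$ | $\langle4.04;0.244\rangle$ | $\langle4.04;0.139\rangle$ |
| $\lvert r_i\rvert$ | $0.006$ | $0.00331$ |
| $\lvert b_i-1\rvert$ | $0.0334$ | $0.013$ |
| $\lvert b_1-b_2\rvert$ | $0.056$ | $0.0192$ |
| $u,\ v$ | $\langle0.2475;0.025\rangle$ | $\langle0.2475;0.0125\rangle$ |
| $\lvert\varepsilon\rvert$ | $0.015$ | $0.005$ |
| $w_i$ | $\langle-0.028;0.0142\rangle$ | $\langle-0.028;0.0108\rangle$ |
| $\lvert g_i\rvert,\ \lvert k_i\rvert$ | $0.0072,\ 0.0064$ | $0.0063,\ 0.0063$ |
| $K$ | $\langle2;0.034\rangle$ | $\langle2;0.03\rangle$ |

*Table 1. Enclosures and upper bounds.*

*Proof.* Let $(x,y)\in U$ and $z\in\langle1.02;0.1\rangle$. Then
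$$|x-y|\le0.8,\qquad|x+y+2z|\le0.42,\qquad|x+y-2z|\le4.42,$$
and $(x,z),(z,y)$ lie in a compact subset of $\Omega$. By (5.1), $|e|\le0.0103+0.0054+0.0136<0.03$. The equation $E=0$ is
$$(z-1.02)(z+3.02)=(t-1.08)-(x+y+2)-0.0004-e.\tag{5.5}$$
On $|z-1.02|=0.1$ the left side has modulus at least $0.394$, and the right side at most $0.3904$. Rouché's theorem gives a unique simple root. The first column of the table follows by substitution in (5.2)–(5.4).

Now let $x=y=p$ be any point of $\langle-1;0.013\rangle$. With $\hat x=1.013$, $\hat z=1.12$ and $\hat\sigma=0.133$, (5.1) gives $|e|\le0.011$. Then (5.5) gives $|z-1.02|\le0.2174/3.94<0.056$, and the second column follows by substitution.

Apply (5.2) to the triple $(\zeta,p,\zeta)$. It shows that the left side of (2.1) differs from $2(1+p)$ by at most $0.0247$. The right side of (2.1) is at most $0.0001$ in modulus. Since $0.0248<2\cdot0.013$, Rouché's theorem gives a unique simple root $p$. ∎

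## 6. A priori bounds

**Proposition 6.1.** *For $(t,h)$ in the box, $\mathcal RS$ is defined on $\Omega$, and*
$$\tilde h\in\mathcal B(0.97),\qquad\lambda\in\langle-0.251;0.021\rangle,\qquad\mu\in\langle0.0621;0.0085\rangle .$$
*Moreover,*
$$|2\mu(\tilde t-s)-(t-1.08)|\le0.17\qquad\text{for all }s\in\Delta'.\tag{6.1}$$

*Proof.* In the coordinates $(x,z,y)$ put $X=(1,-u,0)$, $Y=(0,-v,1)$ and $Z=(0,1,0)$. Then
$$X-Y=(1,-\varepsilon,-1),\qquad X+Y=(1,-u-v,1).$$
The function $\bar S$ is the critical value of $\Phi$ with respect to $z$. Hence, for $V=\xi_1X+\xi_2Y$ and $\xi=(\xi_1,\xi_2)$,
$$d^3\bar S(\xi^3)=d^3\Phi(V^3),\qquad d^4\bar S(\xi^4)=d^4\Phi(V^4)-\frac3D\,d^3\Phi(V,V,Z)^2.\tag{6.2}$$
To see this, expand $\Phi$ along the line with direction $\xi$, using that the second derivative of $z$ along it is $-d^3\Phi(V,V,Z)/D$. All formulas below are polarizations of (5.4) and (6.2).

*Step 1: the scalings.* In Steps 1–3 we work at $(p,p)$. There $|u|,|v|\le0.26$, $|1-u|,|1-v|\le0.765$ and $|f_i|\le0.0144$.

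The term in $\beta$ cancels in $b_1+b_2$. So
$$|b_1b_2-1|\le2(0.0034+0.0034)+0.013^2<0.014,$$
and $-b\in\langle0.2475;0.0125\rangle$.

The number $N$ is the mean of
$$\begin{aligned}d^3\Phi(X,X,X-Y)={}&1+w_1(1-u)^2(1-\varepsilon)-w_2u^2(1+\varepsilon)+f_1-Ku^2\varepsilon\\&-g_1(2u+\varepsilon)+k_1u(u+2\varepsilon)-k_2u^2\end{aligned}$$
and its mirror image. If $w_1=w_2=-0.028$, the first three terms sum to
$$1-0.028\big[1-2u-\varepsilon((1-u)^2+u^2)\big]\in\langle0.98586;0.0008\rangle .$$
The deviations of the $w_i$ contribute at most $0.0071$. The term $f_1$ contributes at most $0.0144$, the term with $K$ at most $0.0007$, and the last three terms at most $0.0042$. Thus $N\in\langle0.986;0.028\rangle$.

This gives the enclosures for $\lambda=b/N$ and $\mu=b^2/N$, and also $|\lambda/N|\le0.284$. Since
$$0.013+0.272\cdot1.42<0.4,\qquad 0.026+0.272\cdot0.55<0.18,$$
the map $(x,y)\mapsto(p+\lambda x,p+\lambda y)$ sends $\bar\Omega$ into the interior of $U$. So $\mathcal RS$ is defined on $\Omega$.

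*Step 2: the coefficient $\tilde\alpha$.* We have $N\tilde\alpha=\frac12d^3\Phi(X,Y,X+Y)$, which equals
$$-\tfrac12Kuv(u+v)\;-\;\tfrac12(1-u-v)\big[w_1v(1-u)+w_2u(1-v)\big]\;+\;\tfrac12\big[-vg_1+v(2u+v)k_1-ug_2+u(u+2v)k_2\big].$$
The first term lies in $\langle-0.03032;0.00537\rangle$ and the second in $\langle0.00263;0.00147\rangle$. In the third, the coefficient of $\beta$ is $\frac12\varepsilon(1+u+v)$, so this term is at most
$$0.00002+0.00323\,(0.26+3\cdot0.26^2)<0.00152 .$$
Therefore $N\tilde\alpha\in\langle-0.0277;0.0084\rangle$, and
$$|\tilde\alpha+0.028|\le\frac{0.0084+0.028^2+0.0001}{0.958}<0.0097 .$$

*Step 3: the coefficient $\tilde\beta$.* We have $2N\tilde\beta=d^3\Phi(X,Y,X-Y)$, which equals
$$-Kuv\varepsilon+\big[w_2u(1-v)(1+\varepsilon)-w_1v(1-u)(1-\varepsilon)\big]+\big[ug_2-vg_1+v(u+\varepsilon)k_1-u(v-\varepsilon)k_2\big].$$
The first term is at most $0.0007$ and the last bracket at most $0.0042$. In the middle bracket the coefficient of $\alpha$ is $\varepsilon[1+u(1-v)+v(1-u)]$, and $|w_i-\alpha|\le0.00072$. So this bracket is at most $0.0003+0.0003$. Hence
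$$|\tilde\beta|\le\frac{0.0055}{2\cdot0.958}<0.0029 .$$

*Step 4: fourth derivatives.* Now we work on $U$. There $|u|,|v|\le m:=0.2725$ and $|1-u|,|1-v|\le m':=0.7775$. Also $|1-2u|,|1-u-v|\le0.555$.

Write $d^3\Phi(X,Y,Z)=c$, $\ d^3\Phi(X,X,Z)=c+d_1$ and $d^3\Phi(Y,Y,Z)=c+d_2$. Then
$$\begin{aligned}
c&=Kuv-[w_1v(1-u)+w_2u(1-v)]-[k_1v+k_2u],\\
c+d_1&=Ku^2+[w_1(1-u)^2+w_2u^2]+g_1-2k_1u,\\
d_1&=Ku\varepsilon+w_1(1-u)(1-\varepsilon)+w_2u(1+\varepsilon)+g_1+[k_2u-k_1(u+\varepsilon)].
\end{aligned}$$
The coefficients of $w_1$ and $w_2$ in $d_1$ add up to $1-\varepsilon(1-2u)$. Table 1 and symmetry give
$$\begin{aligned}
|c|&\le0.1511+0.0179+0.0035<0.173,\\
|c+d_i|&\le0.1511+0.0287+0.0072+0.0035<0.191,\\
|d_i+0.028|&\le0.0086+0.0152+0.0072+0.0036<0.035 .
\end{aligned}$$
In the last line, $0.0086$ bounds $\varepsilon(Ku+0.028(1-2u))$, and $0.0152$ bounds the deviations of the $w_i$.

By (6.2),
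$$\begin{aligned}
\bar S_{1122}&=d^4\Phi(X,X,Y,Y)-\big[(c+d_1)(c+d_2)+2c^2\big]/D,\\
\bar S_{1112}-\bar S_{1122}&=d^4\Phi(X,X,Y,X-Y)-\big[c(2d_1-d_2)-d_1d_2\big]/D,\\
\bar S_{1111}-\bar S_{1122}&=d^4\Phi(X,X,X-Y,X+Y)-\big[c(5d_1-d_2)+d_1(3d_1-d_2)\big]/D .
\end{aligned}$$
The three brackets are at most, respectively,
$$0.191^2+2\cdot0.173^2<0.0964,\qquad 0.173\cdot0.133+0.063^2<0.027,\qquad 0.173\cdot0.322+0.063\cdot0.196<0.0681 .$$

Next,
$$d^4\Phi=A(dx+dz)^4+A(dz+dy)^4+4B(dx^3dz+dx\,dz^3+dz^3dy+dz\,dy^3)+C(dx^4+2dz^4+dy^4),$$
where each monomial has its own value of $A$, $B$ or $C$, bounded as in (3.1). The three values of $d^4\Phi$ above are therefore at most
$$\begin{aligned}
&0.008\cdot2m^2m'^2+0.003\cdot4m^3+0.011\cdot2m^4<0.0011,\\
&0.008\cdot1.015\,mm'(m+m')+0.003(m+2m^3+0.045m^2)+0.011\cdot0.03m^3<0.0028,\\
&0.008\cdot1.015\cdot0.555(m^2+m'^2)+0.003(4m+8m^3)+0.011(1+0.06m^3)<0.018 .
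\end{aligned}$$
Using $|D|\ge3.796$ and $|\lambda/N|\le0.284$, we obtain
$$\begin{aligned}
|\tilde A|&\le0.284\,(0.0011+0.0254)<0.0076,\\
|\tilde B_i|&\le0.284\,(0.0028+0.0072)<0.0029,\\
|\tilde C_i|&\le0.284\,(0.018+0.018)<0.0103 .
\end{aligned}$$
Together with Steps 2 and 3, this proves $\tilde h\in\mathcal B(0.97)$.

*Step 5: the parameter.* By (2.2), $\mu\tilde t=1+t-2\zeta-(1+p)^2-e'$, where $e'$ is the remainder in $E(\zeta,p,\zeta)$. By (5.1), $|e'|\le0.0095$. Using (5.5) at $(p,p)$, we find
$$2\mu\tilde t-0.08-(t-1.08)=\frac{(t-1.08)(\zeta-0.98)+4\,(0.0004+2(1+p)+e)}{\zeta+3.02}-2(1+p)^2-2e'.$$
The right side is at most $0.0404+0.0004+0.019<0.06$. For $s\in\Delta'$,
$$|2\mu s-0.08|\le2\,(0.65\cdot0.0706+0.64\cdot0.0085+0.0003)<0.104 .$$
Adding the two bounds proves (6.1). ∎

The operator $\mathcal R$ is bounded, and its values at points of $\Omega$ depend holomorphically on $S$. It is therefore holomorphic.

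## 7. Hyperbolicity of the fixed point

Let $\gamma$ define a horizontal disc and let $s\in\Delta'$. By (6.1) and Rouché's theorem, the equation $\tilde t(t,\gamma(t))=s$ has exactly one root $t=\varphi(s)$ in $\Delta$, and this root is simple. The map $\varphi:\Delta'\to\Delta$ is univalent. The part of the disc over $\varphi(\Delta')$ is mapped by $\mathcal R$ onto a new horizontal disc, with values in $\mathcal B(0.97)$.

If $\gamma$ is real, then $\varphi$ is real and increasing. Indeed, by (6.1), $\tilde t-s$ is negative at $t=0.9$ and positive at $t=1.26$.

Iterating, we obtain horizontal discs $\gamma_n$ and maps $\varphi_n$ with
$$\mathcal R\big(\varphi_n(s),\gamma_n(\varphi_n(s))\big)=(s,\gamma_{n+1}(s)).\tag{7.1}$$

Let $\rho$ denote the Kobayashi distance on $\Delta'$ or on $\mathcal B$. Holomorphic maps do not increase it. On $\Delta$ and on $\mathcal B(0.97)$ it is bounded and equivalent to the norm distance.

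**Lemma 7.1.** *There is $\theta<1$ such that any two points $(t,h),(t',h')$ of the box with $\tilde t,\tilde t'\in\Delta'$ satisfy*
$$\max\{\rho(t,t'),\rho(\tilde h,\tilde h')\}\le\theta\max\{\rho(\tilde t,\tilde t'),\rho(h,h')\}.$$

*Proof.* Applying the construction above to constant discs gives a holomorphic map $\Gamma:(\tilde t,h)\mapsto(t,\tilde h)$ from $\Delta'\times\mathcal B$ into $\Delta\times\mathcal B(0.97)$. Its image is bounded and stays at positive distance from the boundary of $\Delta'\times\mathcal B$.

Hence there is $\kappa>0$ with the following property. For every holomorphic disc $\psi$ in $\Delta'\times\mathcal B$, the disc $\Gamma\psi(0)+(1+\kappa)(\Gamma\psi-\Gamma\psi(0))$ also lies in $\Delta'\times\mathcal B$. So $\Gamma$ contracts the Kobayashi metric by $\theta=1/(1+\kappa)$, as in [EH]. On a product, this metric is the maximum of the metrics of the factors. ∎

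Two consequences are immediate.

**(a)** If $\rho(\tilde t,\tilde t')\le\rho(\tilde h,\tilde h')$, then both $\rho(t,t')$ and $\rho(\tilde h,\tilde h')$ are at most $\theta\rho(h,h')$.

**(b)** If $\rho(h,h')\le\rho(t,t')$, then $\rho(t,t')\le\theta\rho(\tilde t,\tilde t')$. In particular, every $\varphi_n$ is a $\theta$-contraction.

*Proof of Main Theorem 1.* Consider two orbit segments of length $n$ that start in $\Delta\times\mathcal B(0.97)$ and end at the same $s\in\Delta'$. Backward induction with (a) shows that their final $h$-coordinates, and their penultimate $t$-coordinates, are $O(\theta^n)$ apart. Hence
$$\gamma_n\to\gamma_*,\qquad\varphi_n\to\varphi_*$$
uniformly and exponentially, and the limits do not depend on the initial disc.

By (7.1), the graph of $\gamma_*$ is invariant. The contraction $\varphi_*$ has a fixed point $t_*$. So $S_*=(t_*,\gamma_*(t_*))$ is a fixed point of $\mathcal R$.

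On any horizontal disc, the nested compact sets $\varphi_0\circ\dots\circ\varphi_{n-1}(\Delta)$ shrink to a point. So exactly one point of the disc never leaves the box. For the constant disc $\gamma\equiv h$, call its first coordinate $\tau(h)$. The function $\tau$ is a uniform limit of holomorphic functions of $h$, and its graph is $W^s$.

Since $\tau$ does not increase $\rho$, (a) applies to any two points of $W^s$. Thus $\mathcal R$ contracts $W^s$ by the factor $\theta$, and $\tau$ is $\theta$-Lipschitz. Horizontal discs are $1$-Lipschitz, so they are transversal to $W^s$. This proves part 3 and the uniqueness of $S_*$.

Complex conjugation and the exchange $S(x,y)\mapsto S(y,x)$ preserve the box and commute with $\mathcal R$. By uniqueness, $S_*$ is real and symmetric. The bounds on the scalings come from Proposition 6.1.

Finally, the tangent spaces at $S_*$ to $W^s$ and to the graph of $\gamma_*$ are invariant and complementary. The derivative $D\mathcal R(S_*)$ contracts the first by $\theta$, in an equivalent norm. It multiplies the second, which is a line, by $\delta=1/\varphi_*'(t_*)\ge1/\theta$. ∎

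## 8. The cascade

The normal form makes the bifurcation locus explicit. At $t=0$ the origin is a fixed point with trace $-2$, whatever $h$ is. Along a horizontal disc this fixed point continues as $x=t/4+O(t^2)$, with trace
$$-\frac{S_{11}+S_{22}}{S_{12}}=-2-\frac t2+O(t^2).\tag{8.1}$$
We now follow the orbit of period two that is born there.

**Lemma 8.1.** *For real $h\in\mathcal B$ and $0<t\le1.26$, the function $S=(t,h)$ has a real orbit of period two. It depends continuously on $(t,h)$ and shrinks to the origin as $t\to0$. Its trace is never $2$. The trace equals $-2$ if and only if $t\in\Delta$ and $\tilde t=0$, and then the orbit is $(p,\zeta)$.*

*Proof.* We solve $E(x,y,x)=E(y,x,y)=0$ with
$$x=\sigma/2-\vartheta,\qquad y=\sigma/2+\vartheta,\qquad|\sigma|\le0.1,\qquad|\vartheta|\le1.25 .$$
Here $E(x,y,x)=-t+2\sigma+y^2+e$. By (5.1), $|e|\le0.018$, and $e-\alpha\sigma^2$ vanishes to third order at the origin.

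The difference of the two equations is odd in $\vartheta$. After division by $\vartheta$ it becomes $2\sigma+\hat e(\sigma,\vartheta)=0$. The maximum principle gives $|\hat e|\le0.036/1.25$, and $\hat e(0,0)=0$. So there is a unique simple root $\sigma(\vartheta)$. It is even in $\vartheta$, with $\sigma(0)=0$ and $|\sigma|\le0.0144$.

The mean of the two equations then reads $t=\vartheta^2+q(\vartheta^2)$, where $q(0)=0$ and
$$|q|\le0.0288+0.0001+0.018<0.047 .$$
By the Schwarz lemma, $|q|\le0.031|\vartheta|^2$. By Rouché's theorem there is a unique simple root $\vartheta^2$. It is positive for our $(t,h)$, and we take $\vartheta>0$.

Let $D$ and $D'$ be the values of $\partial_zE$ at $(x,y,x)$ and $(y,x,y)$. Let $b_1=S_{12}(x,y)$ and $b_2=S_{12}(y,x)$. The linearized orbit equation gives
$$\operatorname{trace}=\frac{DD'-b_1^2-b_2^2}{b_1b_2}.$$
The Jacobian of our system is $DD'-(b_1+b_2)^2$. It is nonzero because both roots are simple. So the trace is not $2$.

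The trace is $-2$ exactly when $DD'=(b_1-b_2)^2$, which is equation (2.1). Suppose this holds. We have $|x|,|y|\le1.15$, so (5.2) and (5.3) give
$$|D-2-2y|\le0.024,\qquad|D'-2-2x|\le0.024,\qquad|b_1-b_2|\le0.022 .$$
Hence $D\ge1.96$, $|D'|\le0.0003$ and $|x+1|<0.013$. It follows that $|y-1|\le0.028$, $|\vartheta-1|\le0.021$ and $0.92<t<1.08$. By the uniqueness in Lemma 5.1, $(x,y)=(p,\zeta)$. By (2.2), $\tilde t=0$.

Conversely, suppose that $t\in\Delta$ and $\tilde t=0$. Then $(p,\zeta)$ is an orbit of period two in the region considered. It is therefore the orbit just constructed, and (2.1) says that its trace is $-2$. ∎

**Proposition 8.2.** *Let $S_a$ be a real-symmetric holomorphic family. Suppose that there are a real univalent map $\chi_1:\Delta'\to\mathbb C$ and a horizontal disc $\gamma_1$ such that $\mathcal RS_{\chi_1(s)}=(s,\gamma_1(s))$. Then $S_a$ has a universal cascade.*

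*Proof.* Put $\chi_n=\chi_1\circ\varphi_1\circ\dots\circ\varphi_{n-1}$, so that
$$\mathcal R^nS_{\chi_n(s)}=(s,\gamma_n(s)).$$
Define $a_{n+1}=\chi_n(0)$. Then $a_{n+2}=\chi_n(\varphi_n(0))$, with $0.9\le\varphi_n(0)\le1.26$. Each $\varphi_n$ is increasing, so the sequence $(a_n)$ is strictly monotone. It converges to the unique parameter $a_\infty$ for which $\mathcal RS_{a_\infty}\in W^s$. This gives property 4 of Definition 4.1.

For $0<s\le\varphi_n(0)$, consider the orbit of period two of $(s,\gamma_n(s))$ given by Lemma 8.1. Its trace tends to $2$ as $s\to0$ and is never equal to $2$. It equals $-2$ at $s=\varphi_n(0)$ and nowhere else. So the orbit is elliptic for $0<s<\varphi_n(0)$.

Lift this orbit $n$ times to obtain $O_{n+1}$. Lifting preserves multipliers. It doubles the minimal period, because the even and odd terms of a lifted orbit lie in disjoint discs.

As $s\to0$ the orbit shrinks to the origin of $\mathcal R^nS$. At $s=\varphi_n(0)$ it is $(p,\zeta)$, the lift of the origin of $\mathcal R^{n+1}S$. Together with (8.1), this proves properties 1 and 2.

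It remains to prove property 3. Let $t_k$ be the first coordinate of $\mathcal R^kS_{a_\infty}$, so that $t_k=t_*+O(\theta^k)$. For fixed $n$, set $s_n=0$ and $s_k=\varphi_k(s_{k+1})$. Then $|s_k-t_k|=O(\theta^{n-k})$, and
$$a_\infty-a_{n+1}=t_n\,\frac{\chi_1(s_1)-\chi_1(t_1)}{s_1-t_1}\prod_{k=1}^{n-1}Q_k,\qquad Q_k=\frac{\varphi_k(s_{k+1})-\varphi_k(t_{k+1})}{s_{k+1}-t_{k+1}} .$$
All the points involved lie in a fixed compact subset of $\Delta'$. Since $\varphi_k\to\varphi_*$ exponentially,
$$\delta Q_k=1+O(\theta^k+\theta^{n-k}).$$
As $n\to\infty$, the factor $Q_k$ converges if $k$ is fixed, and also if $n-k$ is fixed. The limits are nonzero, by univalence. The error terms are summable, so $\delta^{n}(a_\infty-a_{n+1})$ has a finite nonzero limit. ∎

## 9. The Hénon family and homoclinic tangencies

*Proof of Main Theorem 2.* Let $t=a-3\in\Delta$ and $h=0$. Although $0\notin\mathcal B$, the renormalization is now explicit:
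$$z=-1+\sqrt{1+t-x-y},\qquad u=v=\frac1{2(1+z)},\qquad p=-1,\qquad N=1,\qquad\lambda=b=-u_0,$$
where $u_0=u(-1,-1)$. The enclosures for $z$, $u$, $b$, $N$ and $\mu$ in Sections 5 and 6 remain valid. Step 5 then applies with $e=e'=0$, so (6.1) holds.

By (6.2),
$$\tilde\alpha=-2u_0^3,\qquad\tilde A=12u_0u^5,\qquad\tilde\beta=\tilde B_i=\tilde C_i=0 .$$
Table 1 gives $|\tilde\alpha+0.028|\le0.0072$ and $|\tilde A|\le0.0047$. Thus $\tilde h\in\mathcal B(0.75)$.

By Rouché's theorem, the hypotheses of Proposition 8.2 hold. Here $\mu\tilde t=a-2\sqrt a$, so $a_2=\chi_1(0)=4$. For $3<a<4$ the orbit $(p,\zeta)$ is reached through the explicit orbit $x=\pm\sqrt{a-3}$, whose trace is $14-4a$. This orbit is elliptic, so the cascade is the one that starts at $a_1=3$.

Definition 2.1 makes sense for every $S$ close to $S^H_a$, whether or not it is in normal form. It uses only the values of $S$ near a compact subset of $\Omega$. By the Cauchy estimates, $\mathcal RS_a$ is uniformly close to $\mathcal RS^H_a$ when $\eta$ is small. Then $\tilde h\in\mathcal B$, and the left side of (6.1) is still less than $0.18$. So Proposition 8.2 applies to $S_a$ as well. ∎

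*Proof of Main Theorem 3.* It is known that rescaled return maps near the tangency converge to the Hénon family [MR, DGG]. We recall the argument, because we need convergence on complex domains.

By Moser's theorem [Mo], in its parametric form (see [DGG, §2.1]), there are symplectic coordinates near the saddle, analytic in $\nu$, in which an iterate of $f_\nu$ is
$$T_0(x,y)=(xL,\;y/L),\qquad L=L(xy,\nu),\qquad L(0,0)>1 .$$
After a change of parameter, another iterate, which follows the orbit of tangency, has the form
$$T_1(x_0+\xi,y)=\big(\nu+d\xi^2+cy+O(|\xi|^3+|\xi y|+|y|^2),\ \ y_0-\xi/c+O(|y|+|\xi|^2)\big).$$
Here $x_0,y_0,c,d$ are analytic in $\nu$ and nonzero.

Put $\epsilon=L(0,0)^{-n}$, and let $\nu$ be complex with $|\nu|\le C\epsilon$, where $C$ is large. Define $x_n,y_n=O(\epsilon)$ by $T_0^n(x_n,y_0)=(x_0,y_n)$. For bounded complex $X,Y$, passing to the point $(x_n+\epsilon^2X,\,y_0+\epsilon Y)$ changes the product $xy$ by $O(\epsilon^2)$. Hence $T_0^n$ sends this point to
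$$\big(x_0+\epsilon X+O(n\epsilon^2),\ \ y_n+\epsilon^2Y+O(n\epsilon^3)\big).$$
In the coordinates $(X,Y)$, the map $T_1T_0^n$ is therefore
$$(X,Y)\mapsto\big(M+dX^2+e_1X+e_2+cY,\ \ e_3-X/c\big)+O(n\epsilon),$$
with real constants $e_j$ and $M=(\nu+cy_n-x_n)/\epsilon^2$.

The numerator of $M$ has $\nu$-derivative $1+O(n\epsilon)$. So for large $n$ we may use $M$ as the parameter, on any prescribed disc. The limit family is affinely equivalent to the Hénon family.

The rescaled maps preserve area and converge uniformly on compact subsets of $\mathbb C^3$. In the coordinates in which $H_a$ is generated by $S^H_a$, their generating functions thus converge to $S^H_a$. Main Theorem 2 applies for all large $n$.

Finally, Duarte [Du] proved that the standard family generically unfolds a quadratic homoclinic tangency at a dense set of parameters in some half-line $[k_0,\infty)$. This gives the last assertion. ∎

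## 10. Comparison with the Eckmann–Koch–Wittwer fixed point

We use the following computer-assisted facts, from [G, Theorem 1 and the remark after Main Theorem 1].

- The Eckmann–Koch–Wittwer operator has a fixed point $s=S_2$, with $S$ symmetric and holomorphic on the bidisc of radius $1.75$.
- Its expanding eigenvalues are $\delta_1\in[8.7202,\,8.7222]$ and $1/\lambda$, where $\lambda=-0.2488\ldots$
- When normalized by $s(0,0)=1$, it has the form $s=s^0+f$. Here $s^0$ is the polynomial tabulated in [G, §5], and the Taylor coefficients $\hat f_{ij}$ of $f$ satisfy $\sum|\hat f_{ij}|\,1.75^{i+j}\le0.0037$.

**Proposition 10.1.** *The normal form of this $S$ is $S_*$. Consequently $\lambda_*=\lambda$ and $\delta=\delta_1$.*

*Proof.* The normal form is obtained by the substitution $x\mapsto x_0+\kappa x$. Here $x_0$ is the only solution of $s_1(x,x)=s_2(x,x)$ in the unit disc, and $\kappa=s_1/(s_{22}-s_{12})$ at $(x_0,x_0)$. Fourth derivatives are multiplied by $\kappa^2/s_1$. The tabulated coefficients and the bound on $f$ give
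$$x_0\in[0.430,0.436],\qquad\kappa\in[0.538,0.545],\qquad|\kappa^2/s_1|\le0.302,$$
$$t\in[1.09,1.18],\qquad\alpha\in[-0.029,-0.026],\qquad\beta=0 .$$

Sections 5 and 6 use the bounds on $A,B_i,C_i$ only on the segments joining $0$ to $(x,z)$ and to $(z,y)$. In the coordinates of [G], the points of these segments have one coordinate of modulus at most $0.44$ and the other at most $1.05$. Termwise estimates at such points give
$$|f_{112}|,|f_{122}|\le0.003,\qquad|f_{222}|\le0.019,$$
$$|s^0_{112}|\le0.02,\qquad|s^0_{122}-s^0_{112}|\le0.003,\qquad|s^0_{222}-s^0_{112}|\le0.012 .$$
Using the symmetry of $S$, we get $|A|\le0.007$, $|B_i|\le0.0028$ and $|C_i|\le0.0103$ on the segments. So Proposition 6.1 applies, and $\tilde h\in\mathcal B$.

The midpoint function of [G] takes the value $1$ at $(0,\lambda)$. In our coordinates this point lies in $U$, and the value lies in $\langle1.02;0.1\rangle$. So the two midpoint functions agree, and $\mathcal R$ fixes the normal form of $S$. That normal form therefore lies in the box and equals $S_*$.

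Passing to the normal form semiconjugates the two operators near their fixed points. The kernel of its derivative consists of infinitesimal translations and scalings, on which the only expanding eigenvalue is $1/\lambda$. Hence $\delta_1$ is an eigenvalue of $D\mathcal R(S_*)$. By Main Theorem 1, $\delta_1=\delta$. ∎

## 11. Concluding remarks

The cascade studied here is a property of the quadratic family itself: each of its orbits is followed from birth to its own doubling, and the whole sequence converges at a universal rate. The estimates made by hand do not determine the digits of that rate. For those we rely on Section 10.

We have not treated families of finite smoothness. Nor have we treated Hénon maps with Jacobian strictly between $0$ and $1$, where one expects renormalization to leave $S_*$ and approach the Feigenbaum fixed point. Our box is too small to follow that passage.
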